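\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{nota}[subsection]{Notations}
\newtheorem{cons}[subsection]{Construction}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\G{{\mathbb G}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\La{\Lambda}
\def\Alb{{\rm Alb}}
\def\Spec{{\rm Spec}}
\def\Frac{{\rm Frac}}
\def\dv{{\rm div}}
\def\ra{\rightarrow}
\def\ovl{\overline}

\title[Zariski neighborhoods]{Reconstruction of Zariski neighborhoods}
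\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every smooth variety of dimension at least two over $\ovl{\Q}$ or $\ovl{\F}_p$
has a basis of Zariski open sets which can be reconstructed from their geometric
pro-$\ell$ homotopy types, with no Galois action. Over $\ovl{\Q}$ these sets can
be chosen so that the underlying manifold carries only one algebraic structure,
up to complex conjugation.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\ell$ be a prime. Ground fields are algebraically closed, of characteristic
$\neq \ell$, and varieties are irreducible and quasi-projective. For a smooth
variety $V$, let $\pi^c(V)$ be the maximal two-step nilpotent pro-$\ell$ quotient
of its \'etale fundamental group. This group is topologically finitely generated.
Put $\La=\ovl{\Q}_\ell$ and $H^i(V)=H^i_{\rm et}(V,\La)$, and trivialize the Tate
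twist. We will use
\begin{itemize}
\item the span $T(V)\subset H^1(V)$ of the Kummer classes $[u]$ of units
$u\in \cO(V)^*$;
\item the subspace $W(V)\subset H^1(V)$ of classes which come from abelian
varieties;
\item the kernel $R(V)$ of the cup product $\wedge^2H^1(V)\ra H^2(V)$.
\end{itemize}
The group $\pi^c(V)$ determines the pair $(H^1(V),R(V))$. We say that a morphism
of schemes $f:V\ra U$ {\em realizes} a linear map $\phi$ from $T(U)$, or from
$H^1(U)$, to $H^1(V)$ if there is a $c\in\La^*$ such that
$$
\phi[u]=c\,[f^*u]\quad\text{for all units } u.
$$
It realizes an isomorphism of fundamental groups if it realizes the induced map
on $H^1$. Our main results are the following.

\begin{Theo}
\label{thm:etale}
Let $X$ be a smooth variety of dimension $n\ge 2$ over $k=\ovl{\Q}$ or
$\ovl{\F}_p$. Every closed point of $X$ has a basis of affine neighborhoods $U$
such that, for every smooth variety $V/k$:
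\begin{itemize}
\item[(1)] every isomorphism $\pi^c(V)\simeq\pi^c(U)$ is realized by a morphism
$f:V\ra U$, semilinear over an automorphism of $k$;
\item[(2)] if $\dim V=n$ and the isomorphism comes from an isomorphism of
pro-$\ell$ \'etale homotopy types, then $f$ is finite, surjective and radicial.
In characteristic zero it is an isomorphism.
\end{itemize}
\end{Theo}

\begin{Theo}
\label{thm:top}
For $k=\ovl{\Q}\subset\C$ the neighborhoods $U$ can be chosen so that, in
addition, for every smooth complex variety $V$:
\begin{itemize}
\item[(1)] every isomorphism $\pi_1(V(\C))\simeq \pi_1(U(\C))$ is realized by a
morphism of complex varieties from $V$, or from its complex conjugate, to $U_\C$;
\item[(2)] if $\dim V=n$ and $V(\C)$ is homotopy equivalent to $U(\C)$, then $V$
is isomorphic to $U_\C$ or to its complex conjugate.
\end{itemize}
\end{Theo}

This gives a topological criterion, in the spirit of Belyi's theorem, for a
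function field to be defined over the algebraic numbers.

\begin{Coro}
\label{coro:belyi}
A complex variety of dimension $\ge 2$ is birational to a variety defined over
$\ovl{\Q}$ if and only if it has a smooth dense open subset $U$ such that every
smooth variety homeomorphic to $U$ is isomorphic to $U$ or to its complex
conjugate.
\end{Coro}

Both theorems rest on a functorial statement, valid over all ground fields.

\begin{Theo}
\label{thm:hom}
Let $X$ be a smooth variety of dimension $\ge 2$ over an algebraically closed
field $k$. Every closed point of $X$ has a basis of affine neighborhoods
$U=\Spec(B\otimes_Ak)$, where $A\subset k$ and $B\subset k[U]$ are finitely
generated rings and the classes of $B^*$ span $T(U)$, with the following
property. Let $V$ be a smooth variety over an algebraically closed field $k'$, of
any dimension and any characteristic $\neq\ell$. Let $\phi:T(U)\ra H^1(V)$ be a
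linear map such that either
\begin{itemize}
\item[(a)] $\phi$ is injective modulo $W(V)$, and $\phi[u]\cup\phi[u']=0$ exactly
when the units $u,u'$ are algebraically dependent; or
\item[(b)] $\phi$ extends to an isomorphism $H^1(U)\simeq H^1(V)$ carrying $R(U)$
onto $R(V)$.
\end{itemize}
Then $\phi$ is realized by a morphism $V\ra \Spec(B)$ lying over a $k'$-point of
$\Spec(A)$. This morphism is unique, up to Frobenius twist in positive
characteristic.
\end{Theo}

The theorems fail for curves. The example $V=U\times\A^1$ shows that a morphism
is the most one can ask for in Theorem~\ref{thm:etale}(1). Pullback along a
dominant morphism satisfies (a). We assert nothing about $\phi$ outside $T(U)$.
However, $T(U)=H^1(U)$ when $X$ is projective and $H^1(X)=0$.

Bogomolov \cite{B} proposed to recover a function field of dimension $\ge2$ from
the two-step nilpotent quotient of its pro-$\ell$ Galois group. Bogomolov and
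Tschinkel did so for surfaces over $\ovl{\F}_p$ in \cite{BT}, which is our
starting point. Higher dimensions were treated in \cite{BT11}, \cite{Pop}, and
arbitrary ground fields in \cite{OAI}. Topaz \cite{Top} obtained a variant using
cup products together with mixed Hodge structures. These are birational results
about isomorphisms between objects of infinite rank. Here a single finitely
generated group is used, an open subvariety is recovered, and it is compared with
all smooth varieties. We neither use nor reprove the birational theorems.

Grothendieck predicted that smooth varieties have bases of anabelian open sets.
Schmidt and Stix \cite{SS} and Hoshi \cite{Ho} proved this over arithmetic fields
of characteristic zero, where the Galois action is part of the data.
Theorem~\ref{thm:etale} is a counterpart with no such action, in every
characteristic. Rigidity statements like Theorem~\ref{thm:top} are known for
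special varieties, such as locally symmetric ones \cite{Siu} and rigid quotients
of products of curves \cite{Cat}. Theorem~\ref{thm:top} gives them in every
birational class over $\ovl{\Q}$. A different characterization of varieties over
$\ovl{\Q}$, by coverings of rigid arrangements, is due to Paranjape \cite{Par}.

Several ingredients adapt earlier ideas. Proposition~\ref{prop:pencil} is a
theorem of Castelnuovo--de Franchis type, modeled on the study of commuting
elements in \cite{BT}; compare also \cite{Ara}, \cite{Tot}. A functional equation
close to that of Section~\ref{sect:fe} appears, in characteristic zero, in
\cite{BT09}. Encoding a ring by a finite configuration goes back to von Staudt
and Mn\"ev. The quaternionic obstruction in Section~\ref{sect:weights} is
Serre's. Belyi maps were used to separate Galois conjugate surfaces in
\cite{BCG}, \cite{GJ}. The main new point is a finite configuration which
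controls {\em all} units of its own complement (Section~\ref{sect:nbhd}).

\section{Cohomology of open varieties}
\label{sect:coh}

\begin{nota}
Let $V/k$ be smooth, with function field $L$. Let $L^i$ be the perfect closure of
$L$, and put
$$
Y=\P^1\setminus\{0,1,\infty\}.
$$
Restriction to a dense open subset is injective on $H^1$. We write $H^1(L)$ for
the union over such subsets. Kummer classes embed $(L^*/k^*)\otimes\La$ in
$H^1(L)$, and they extend uniquely to $(L^i)^*$.
\end{nota}

We use the following standard facts.

{\em Fundamental groups.} The space $R(V)$ is the image of the dual of the
commutator map of $\pi^c(V)$. Thus isomorphisms of the groups $\pi^c$, or of
topological fundamental groups, preserve $R$.

{\em Albanese varieties.} Serre's semi-abelian Albanese variety satisfies
$H^1(\Alb(V))=H^1(V)$. See \cite{SpS} when $V$ has a smooth projective
compactification. In general, take an alteration $V'\ra V$ as in \cite{dJ}.
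Summation over the fibers gives a map $V\ra \Alb(V')$, regular in codimension one
and hence everywhere, and it induces the trace on $H^1$, which is surjective. The
space $W(V)$ is the $H^1$ of the maximal abelian quotient of $\Alb(V)$, and
$T(V)\cap W(V)=0$. The functor $H^1$ is exact on semi-abelian varieties.

{\em Residues.} A class in $H^1$ extends across a smooth divisor $D$ iff its
residue $\partial_D$ vanishes. If $\gamma$ extends, then
\begin{equation}
\label{eqn:res}
\partial_D(\delta\cup\gamma)=\pm\,\partial_D(\delta)\,\gamma|_D .
\end{equation}
Suppose that $V$ is the complement of a simple normal crossing divisor in a
smooth projective variety $\ovl V$. Then $W(V)=H^1(\ovl V)$, and
$\sum_D\partial_D(\delta)D$ is numerically trivial for all $\delta\in H^1(V)$.
The kernel of $H^2(\ovl V)\ra H^2(V)$ is spanned by the boundary components.

\begin{lemm}
\label{lemm:dep}
Two units $u,u'$ satisfy $[u]\cup[u']=0$ iff they are algebraically dependent.
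\end{lemm}

\begin{proof}
If they are dependent, the map $(u,u')$ factors through an affine curve. If not,
choose a divisorial valuation which is nonzero on $u$ and for which $u'$ has
transcendental residue, and apply \eqref{eqn:res}.
\end{proof}

\begin{lemm}
\label{lemm:min}
For every subspace $\Pi\subset H^1(V)$ there is a morphism $a_\Pi:V\ra G_\Pi$ to
a semi-abelian variety such that
\begin{itemize}
\item $\Pi$ is pulled back from $G_\Pi$;
\item if $\Pi$ vanishes on a smooth variety $Z\ra V$, then $a_\Pi$ is constant on
$Z$.
\end{itemize}
\end{lemm}

\begin{proof}
Divide $\Alb(V)$ by the largest semi-abelian subvariety on which $\Pi$ vanishes.
This subvariety contains the image of $\Alb(Z)$.
\end{proof}

\section{Pencils}
\label{sect:pencils}

\begin{defn}
A {\em pencil} on $V$ is a morphism onto a smooth curve $C$ such that $k(C)$ is
algebraically closed in $k(V)$. We regard $H^1(C)$ as a subspace of $H^1(V)$.
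\end{defn}

A pencil is determined by its subfield. Two distinct pencils give a dominant map
to the product of the two curves.

\begin{prop}
\label{prop:pencil}
Let $\alpha,\beta\in H^1(V)$ be linearly independent modulo $W(V)$, with
$\alpha\cup\beta=0$. Then $\alpha,\beta\in H^1(C)$ for a pencil $V\ra C$, and $C$
is affine.
\end{prop}

\begin{proof}
Put $\Pi=\langle\alpha,\beta\rangle$. It suffices to show that the image of
$a_\Pi$ has dimension $\le1$. Indeed, $a_\Pi$ then factors through a pencil, and
$C$ is affine because $\alpha\notin W(V)$.

Suppose the contrary. Choose finitely many curves in $V$ which generate
$\Alb(V)$, including two whose images in $G_\Pi$ have distinct one-dimensional
closures. By Bertini's theorem they lie on an irreducible surface. Let $S$ be a
resolution of this surface. Its image in $G_\Pi$ has dimension two. Since
$\Alb(S)\ra\Alb(V)$ is surjective, $\alpha$ and $\beta$ remain independent modulo
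$W(S)$. Choose a simple normal crossing compactification $\ovl S$.

Call a boundary component $D$ {\em active} if $\partial_D$ is nonzero on $\Pi$.
For such $D$, let $\gamma\in\Pi$ span the kernel of $\partial_D$. By
\eqref{eqn:res}, $\gamma$ vanishes on a dense open subset of $D$. Hence
$\partial_{D'}\gamma=0$ for every boundary component $D'$ meeting $D$. So the
line $\La\gamma$ is constant along each connected component $Z$ of the union of
the active curves. No nonzero element of $\Pi$ lies in $W(S)$. Therefore there
are two such components $Z,Z'$ whose classes $\gamma,\gamma'$ form a basis of
$\Pi$.

The divisor $\sum_D\partial_D(\gamma')D$ is numerically trivial. Its part
supported on $Z$ is nonzero and orthogonal to all components of $Z$. Thus the
intersection matrix of $Z$ is degenerate.

The class $\gamma$ extends to the open set
$$
S_\gamma=\ovl S\setminus\bigcup_{\partial_D\gamma\neq0}D ,
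$$
which contains $Z$, and $\gamma$ vanishes on the components of $Z$. By
Lemma~\ref{lemm:min}, the nonconstant map $a_\gamma$ on $S_\gamma$ contracts $Z$.
Extend it to a morphism of projective varieties by blowing up outside $S_\gamma$.
Curves contracted by a generically finite morphism have a negative definite
intersection matrix, so the image is a curve. By Zariski's lemma, $Z$ is the
support of a whole fiber of the Stein factorization. A general fiber $F$ is
therefore a complete curve in $S_\gamma$. In particular, it misses $Z'$.

By symmetry, $Z'$ supports a whole fiber of the fibration defined by
$a_{\gamma'}$. So $a_{\gamma'}$ is constant on $F$. Thus both $\gamma$ and
$\gamma'$ vanish on the normalization of $F\cap S$, and $a_\Pi$ contracts this
curve. Such curves cover a dense subset of $S$, which is a contradiction.
\end{proof}

\begin{lemm}
\label{lemm:three}
Let $V\ra C_i$, $i=1,2,3$, be distinct pencils. Let
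$\alpha_i\in H^1(C_i)\setminus W(V)$ satisfy $\alpha_1+\alpha_2+\alpha_3=0$. Then
$\alpha_i=c\,[\xi_i]$, for one scalar $c$ and units $\xi_i$ on $C_i$.
\end{lemm}

\begin{proof}
Let $G$ be the quotient of $\prod_i\Alb(C_i)$ by the subgroup generated by the
differences of points in the image of $V$. The class
$(\alpha_1,\alpha_2,\alpha_3)$ vanishes on this subgroup, so it comes from $G$.
The maps $g_i:C_i\ra G$ are nonconstant, and $g_1+g_2+g_3$ is constant on $V$.
Since $V$ dominates $C_1\times C_2$, the set $g_1(C_1)+g_2(C_2)$ has dimension
one. Hence the three curves lie in cosets of a single one-dimensional subgroup.
They generate $G$, so $\dim G=1$. As $\alpha_1\notin W(V)$, we get $G=\G_m$.
\end{proof}

\section{A functional equation}
\label{sect:fe}

In this section $L$ is a function field over an algebraically closed field $k$.
We write $a\sim b$ if $a/b\in k^*$.

\begin{lemm}
\label{lemm:prod}
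Let $\xi,\eta$ be nonconstant functions on smooth projective curves
$\Gamma_1,\Gamma_2$. The algebraic closure of $k(\xi/\eta)$ in
$k(\Gamma_1\times\Gamma_2)$ has the form $k(\xi_0/\eta_0)$, where
$\xi_0\in k(\Gamma_1)$, $\eta_0\in k(\Gamma_2)$, and $\xi\sim\xi_0^m$,
$\eta\sim\eta_0^m$ for some $m\geq1$.
\end{lemm}

\begin{proof}
The algebraic closure is the function field of a smooth projective curve
$\Gamma$. The map $\Gamma_1\times\Gamma_2\dashrightarrow\Gamma$ is regular
exactly where the map $\xi/\eta$ to $\P^1$ is regular. It has points of
indeterminacy, so $\Gamma$ is rational. In particular, every point of $\Gamma$ is
the image of a curve.

The zeros of $\xi/\eta$ are the curves $P\times\Gamma_2$ with $\xi(P)=0$ and the
curves $\Gamma_1\times Q$ with $\eta(Q)=\infty$. A curve of the first kind meets
a curve of the second kind at a point where $\xi/\eta$ is regular. So they all
map to the same point of $\Gamma$. The same holds for the poles. Thus
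$\xi/\eta=\omega^m$ for a coordinate $\omega$ on $\Gamma$. Restricting $\omega$
to general fibers of the two projections gives $\xi_0$ and $\eta_0^{-1}$.
\end{proof}

\begin{prop}
\label{prop:fe}
Let $\xi,\xi',\eta,\eta',\zeta\in L^*$ be multiplicatively independent modulo
$k^*$. Suppose that each of the pairs
\begin{equation}
\label{eqn:pairs}
(\xi,\xi'),\quad(\eta,\eta'),\quad
\Big(\frac{\xi}{\eta},\frac{\zeta}{\eta}\Big),\quad
\Big(\frac{\xi'}{\eta'},\frac{\zeta}{\eta'}\Big),\quad
\Big(\frac{\xi\eta'}{\xi'\eta},\frac{\zeta}{\xi'\eta}\Big)
\end{equation}
is algebraically dependent, and that their first entries are pairwise
algebraically independent. Then there are $x,y\in L$ and $m\in\Q^*$ such that
$$
([\xi],[\xi'],[\eta],[\eta'],[\zeta])=m\,([x],[1-x],[y],[1-y],[x-y]).
$$
\end{prop}

\begin{proof}
Let $\cC_1,\cC_2\subset\G_m^2$ be the closed curves parametrized by $(\xi,\xi')$
and $(\eta,\eta')$. They are not cosets, so their stabilizers in $\G_m^2(k)$ are
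finite. Raising all five functions to a power which kills these stabilizers, we
may assume that the stabilizers are trivial. Let $\Gamma_i$ be the smooth
projective model of $\cC_i$, and put $F=k(\Gamma_1\times\Gamma_2)\subset L$.

The function $\zeta$ is algebraic over $F$. The quotient of $\zeta$ by one of its
conjugates over $F$ is algebraic over both $k(\xi/\eta)$ and $k(\xi'/\eta')$, so
it is constant. Taking the norm, we find that $\zeta^M\in F$ for some $M\ge1$.

Call a curve in $\Gamma_1\times\Gamma_2$ {\em transverse} if it dominates both
factors. By Lemma~\ref{lemm:prod}, $(\zeta/\eta)^M$ is a rational function of
$\xi_0/\eta_0$. By multiplicative independence it is not a monomial. So the
transverse part of $\dv(\zeta^M)$ is supported on a nonempty union of whole
curves $\{\xi_0=a\eta_0\}$, with $a\in k^*$. The same reasoning applies to the
fourth and fifth pairs.

Let $\Delta$ be a transverse component of $\dv(\zeta^M)$. Both $\xi/\eta$ and
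$\xi'/\eta'$ are constant on $\Delta$. Hence $\cC_1$ is a translate of $\cC_2$,
and $\Delta$ is the graph of the translation. Since the stabilizers are trivial,
$\Delta$ is unique. Thus some curve $\{\xi_0=a\eta_0\}$ is supported on the graph
of an isomorphism $\Gamma_2\simeq\Gamma_1$. This forces $\xi_0$ to have separable
degree one. Consequently $\Gamma_1\simeq\P^1$, and $\dv(\xi)$ is supported at two
points. Likewise, each of $\dv(\xi')$ and $\dv(\xi/\xi')$ is supported at two
points.

The divisors of $\xi$ and $\xi'$ are not proportional. So they have exactly one
point in common, and they have the same multiplicity there. In a suitable
coordinate $x$ on $\Gamma_1$ we get $\xi\sim x^m$ and $\xi'\sim(1-x)^m$, with
$m\in\Z\setminus 0$. Transport $x$ along $\Delta$ to a coordinate $y$ on
$\Gamma_2$. Then $\eta\sim y^m$ and $\eta'\sim(1-y)^m$. The third and fourth
pairs now give
$$
\zeta^M\sim y^{mM}\Big(\frac xy\Big)^{e}\Big(\frac{x-y}{y}\Big)^{j}
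\sim(1-y)^{mM}\Big(\frac{1-x}{1-y}\Big)^{e'}\Big(\frac{x-y}{1-y}\Big)^{j'} .
$$
Comparing factors, we obtain $e=0$ and $j=mM$.
\end{proof}

\begin{lemm}
\label{lemm:unique}
Let $x,x'\in L^i\setminus k$ and $c,c'\in\La^*$ satisfy $c[x]=c'[x']$ and
$c[1-x]=c'[1-x']$. In characteristic zero, $(c',x')=(c,x)$. In characteristic
$p$, $(c',x')=(c/p^r,x^{p^r})$ for some $r\in\Z$.
\end{lemm}

\begin{proof}
After Frobenius twists we may assume that $x,x'\in L$ and that $dx,dx'\neq0$.
The ratio $c/c'$ is rational, say $m/m'$ in lowest terms. Then $x^m\sim x'^{m'}$
and $(1-x)^m\sim(1-x')^{m'}$, so
$$
m\,\frac{dx}{x}=m'\,\frac{dx'}{x'},\qquad
m\,\frac{dx}{1-x}=m'\,\frac{dx'}{1-x'} .
$$
If one of $m,m'$ vanished in $k$, so would the other. Hence neither does, and
dividing the two equations gives $x=x'$. Then $c=c'$.
\end{proof}

\section{Exceptional units}
\label{sect:exc}

Let $U/k$ and $V/k'$ be smooth, and put $L=k'(V)$. A linear map
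$\phi:T(U)\ra H^1(V)$ is called {\em admissible} if it satisfies condition (a) of
Theorem~\ref{thm:hom}. In this section we fix an admissible $\phi$.

\begin{defn}
A nonconstant function $a$ is an {\em exceptional unit} on $U$ if $a$ and $1-a$
are units. Two exceptional units $a,b$ are {\em linked} if they are algebraically
independent and $a-b$ is a unit.
\end{defn}

\begin{prop}
\label{prop:five}
Let $a,b$ be linked. Then there are $c\in\La^*$ and algebraically independent
$x,y\in L$ such that $\phi$ sends $[a],[1-a],[b],[1-b],[a-b]$ to
$$
c[x],\quad c[1-x],\quad c[y],\quad c[1-y],\quad c[x-y].
$$
\end{prop}

\begin{proof}
Denote the five images by $\alpha,\alpha',\beta,\beta',\gamma$. They are
independent modulo $W(V)$. The functions
$$
a,\quad b,\quad \frac ab,\quad\frac{1-a}{1-b},\quad\frac{a(1-b)}{(1-a)b}
$$
are pairwise algebraically independent exceptional units. For each such function
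$w$ we have $\phi[w]\cup\phi[1-w]=0$. Proposition~\ref{prop:pencil} gives pencils
$V\ra C_1,\dots,C_5$ whose groups $H^1(C_i)$ contain, respectively,
\begin{gather*}
\{\alpha,\alpha'\},\quad\{\beta,\beta'\},\quad\{\alpha-\beta,\gamma-\beta\},
\quad\{\alpha'-\beta',\gamma-\beta'\},\\
\{\alpha-\alpha'-\beta+\beta',\gamma-\alpha'-\beta\}.
\end{gather*}
Since $H^2(C_i)=0$ and $\phi$ is admissible, these pencils are distinct.

Let $\mathcal Q\subset H^1(L)$ be the $\Q$-span of the Kummer classes. Apply
Lemma~\ref{lemm:three} to the triples $(C_1,C_2,C_j)$, for $j=3,4,5$. We get
scalars $c,c',c''$ with
$$
\alpha,\beta\in c\mathcal Q,\qquad\alpha',\beta'\in c'\mathcal Q,\qquad
\alpha-\alpha'\in c''\mathcal Q .
$$
As $\alpha$ and $\alpha'$ are independent, the ratios of $c,c',c''$ are rational.
The same lemma, applied to the relation
$(\gamma-\beta)-(\gamma-\beta')=\beta'-\beta$, gives $\gamma\in c\mathcal Q$.

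After dividing $c$ by an integer, we may therefore write the five classes as $c$
times the classes of functions $\xi,\xi',\eta,\eta',\zeta\in L^*$. By
Lemma~\ref{lemm:dep}, a function whose class lies in $H^1(C_i)$ belongs to
$k'(C_i)$. So the pairs \eqref{eqn:pairs} lie in the five distinct fields
$k'(C_i)$, and Proposition~\ref{prop:fe} applies.
\end{proof}

\begin{defn}
Fix $c\in\La^*$. An exceptional unit $a$ is {\em controlled} if there is an
$\iota(a)\in L^i$ such that
$$
\phi[a]=c\,[\iota(a)],\qquad\phi[1-a]=c\,[1-\iota(a)].
$$
By Lemma~\ref{lemm:unique}, $\iota(a)$ is then unique.
\end{defn}

\begin{lemm}
\label{lemm:arith}
Let $a,b$ be algebraically independent exceptional units.
\begin{itemize}
\item[(1)] If $a$ is controlled and linked to $b$, then $b$ is controlled and
$\phi[a-b]=c[\iota(a)-\iota(b)]$.
\item[(2)] If $a+b$ is an exceptional unit and one of $a,b,a+b$ is controlled,
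then all three are, and $\iota(a+b)=\iota(a)+\iota(b)$.
\item[(3)] If $ab$ is an exceptional unit and $a$ is controlled, then $b$ and
$ab$ are controlled, and $\iota(ab)=\iota(a)\iota(b)$.
\end{itemize}
\end{lemm}

\begin{proof}
For (1), apply Proposition~\ref{prop:five}. By Lemma~\ref{lemm:unique}, a
simultaneous Frobenius twist of $x$ and $y$ turns its scalar into $c$.

In (2), $a+b$ is linked to both $a$ and $b$. By (1), all three are controlled,
and there are constants $\lambda,\mu\in k'$ with
$$
\iota(a+b)=\iota(a)+\lambda\,\iota(b)=\mu\,\iota(a)+\iota(b).
$$
The functions $\iota(a)$ and $\iota(b)$ are not proportional, so $\lambda=\mu=1$.

In (3), $a^{-1}$ is controlled, with $\iota(a^{-1})=\iota(a)^{-1}$. It is linked
to $b$, since $a^{-1}-b=(1-ab)/a$. By (1), $\phi[1-ab]=c[1-\iota(a)\iota(b)]$.
\end{proof}

\section{Neighborhoods}
\label{sect:nbhd}

Lemma~\ref{lemm:arith} lets us transport finitely many ring identities, at the
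price of removing divisors. Removing a reducible divisor may create new units
over which we have no control. We therefore arrange that every removed divisor is
the whole zero locus of a function in our list.

Let $U_0\subset\A^N$ be a smooth affine variety of dimension $\ge2$ over $k$, and
let $x_0\in U_0(k)$. Fix also a nonconstant $u_0\in k[U_0]$. It matters only in
Section~\ref{sect:belyi}.

\begin{lemm}
\label{lemm:net}
Let $M\subset k[U_0]$ be a finite-dimensional subspace. Let $s,t$ be general
polynomials of sufficiently large degree $d$. Then $s,t$ are algebraically
independent on $U_0$. For all $(\lambda,\mu)\neq(0,0)$ and $m\in M$, the zero
locus of $\lambda s+\mu t+m$ in $U_0$ is an irreducible divisor on which $u_0$ is
nonconstant.
\end{lemm}

\begin{proof}
We use a theorem of Benoist \cite{Ben}: for a projective variety of dimension
$\ge2$ and $d\ge 2$, the forms of degree $d$ which do not cut out an irreducible,
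generically reduced divisor form a closed cone of codimension $\ge d-1$. Apply it
to the closure of $U_0$. For large $d$, the sum of this cone and a lift of $M$
has codimension $\ge2$. So it meets a general plane $\langle s,t\rangle$ only at
the origin. The resulting divisors have degree $d\deg U_0$. For large $d$ they
can lie neither at infinity nor in a fiber of $u_0$. Independence of general
$s,t$ is clear.
\end{proof}

Choose such $s,t$ for $M=k$, and put $\cL=\langle1,s,t\rangle_k$. After adding
constants to $s$ and $t$, we may assume that $1,s(x_0),t(x_0)$ are linearly
independent over the prime field.

\begin{lemm}
\label{lemm:general}
Let $a\neq0$, $b$ and $w\notin k$ be elements of $k[U_0]$, and let $h\in\cL$ be
general.
\begin{itemize}
\item[(1)] If $a$ and $b$ have no common zero, then the zero locus of $b+ah$ is
irreducible, misses $x_0$, and lies in no fiber of $u_0$.
\item[(2)] The functions $b+h$ and $w$ are algebraically independent.
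\end{itemize}
\end{lemm}

\begin{proof}
The locus in (1) is the preimage of a general hyperplane under the map
$(s,t,b/a):\{a\neq0\}\ra\A^3$, whose image has dimension $\ge2$. It is
irreducible by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou}, and it misses
$x_0$. Suppose that $u_0$ were constant on it. Then infinitely many of these loci
through a general point would coincide with one component of a fiber of $u_0$. A
nonzero element of $\cL$ would vanish on that component, contrary to
Lemma~\ref{lemm:net}.

In (2), the $h$ for which $b+h$ is algebraic over $k(w)$ form an affine subspace
of $\cL$, possibly empty. It is proper, since $s$ and $t$ are independent.
\end{proof}

\begin{cons}
\label{cons}
Choose a finitely generated ring $A_0\subset k$ containing $s(x_0)$ and $t(x_0)$.
Choose a finitely generated flat $A_0$-algebra $B_0\subset k[U_0]$ with
$B_0\otimes_{A_0}k=k[U_0]$. We arrange that $s,t\in B_0$ and that the classes of
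$B_0^*$ span $T(U_0)$. Let $\cE\subset B_0$ be a finite set consisting of
elements of $B_0^*$ whose classes span $T(U_0)$, and of nonzero generators of the
ring $A_0$.

Since $B_0$ is finitely presented, there is a finite set $\cS\subset B_0$,
containing $0,1,s,t$ and $\cE$, with the following property. As a ring, $B_0$ is
presented by the generators $\cS$, the relation that $1\in\cS$ is the unit
element, and the identities $r+r'=r''$ and $rr'=r''$ which hold among elements of
$\cS$.

In characteristic zero, put $P_\infty=\Z_{\ge0}$, and let $P$ denote an interval
$\{0,1,\dots,N'\}$. In characteristic $p$, let $P_\infty\subset\ovl{\F}_p$ be an
infinite field linearly disjoint from $\Frac(B_0)$ over $\F_p$, and let $P$
denote a finite subfield of $P_\infty$. Such a $P_\infty$ exists because
$\Frac(B_0)\cap\ovl{\F}_p$ is finite. Put $s'=1-s$ and
$$
\cL_P=\{\lambda s+\mu t+\nu s'\,|\,\lambda,\mu,\nu\in P\}.
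$$
The union of the sets $\cL_P$ is Zariski dense in $\cL$. From this union we
choose general elements $h_1,h_2,h_3,h_4$, one after another, and we {\em mark}
the following functions.
\begin{itemize}
\item[(M1)] The functions $s,s',t$, and
$$
r+h_1,\qquad r+h_2,\qquad(r+h_1)(r'+h_2),\qquad gh_2,
$$
for $r,r'\in\cS$ and $g\in\cE$. Call this set $\cN$.
\item[(M2)] Take a finite generating set for the group of $\Z$-linear relations
among the elements of $\cN$. Write each relation as $\pm w_1\pm\dots\pm w_m=0$,
allowing repetitions, and adjoin the trivial relations $w-w=0$ for $w\in\cN$. For
each of these relations, mark all partial sums
$$
h_3\pm w_1\pm\dots\pm w_j,\qquad 0\le j\le m.
$$
\item[(M3)] All nonconstant elements of $\cL_P$, where $P$ is large and
$h_1,\dots,h_4\in\cL_P$.
\item[(M4)] Possibly, the function $h_1h_2/h_4$.
\end{itemize}
By Lemma~\ref{lemm:general}(2), we may assume that $r+h_1$ and $r'+h_2$ are
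algebraically independent. Likewise, we may assume that each partial sum in (M2)
is independent of each element of $\cN$, and that $h_4$ is independent of
$h_1h_2$.

Put $A=A_0[P]$. Let $B$ be obtained from $B_0[P]$ by inverting $w$ and $1-w$ for
all marked $w$. In characteristic $p$ we have $B_0[P]=B_0\otimes_{\F_p}P$. In all
cases $B$ is flat over $A$, and $U=\Spec(B\otimes_Ak)$ is an affine open subset
of $U_0$.
\end{cons}

\begin{lemm}
\label{lemm:props}
The choices can be made so that:
\begin{itemize}
\item[(1)] $x_0\in U$, and no component of $U_0\setminus U$ lies in a fiber of
$u_0$;
\item[(2)] the marked functions embed $U$ as a closed subvariety of a power of
$Y$;
\item[(3)] $T(U)$ is spanned by the classes $[g]$, $[w]$, $[1-w]$, with $g\in\cE$
and $w$ marked;
\item[(4)] $\dim T(U)$ is odd and larger than $\frac12\dim H^1(U)$.
\end{itemize}
\end{lemm}

\begin{proof}
For a marked $w$, each of $w$ and $1-w$ is a product of powers of elements of
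$\cE$, of nonconstant elements of $\cL$ with coefficients in the ring generated
by $P$, and of functions covered by Lemma~\ref{lemm:general}(1). For example,
$$
1-(r+h_1)(r'+h_2)=b+ah_2,\quad\text{with}\quad a=-(r+h_1),\quad b=1+ar'.
$$
The elements of $\cL$ which occur have irreducible zero loci, not contained in
fibers of $u_0$, by Lemma~\ref{lemm:net}. They do not vanish at $x_0$, because
$1,s(x_0),t(x_0)$ stay linearly independent over the field generated by $P$. This
proves (1).

It also shows that every component of $U_0\setminus U$ is the whole zero locus of
one of the functions $w$, $1-w$, or of $h_4-h_1h_2$ in case (M4). This gives (3).
Assertion (2) holds because $r=(r+h_1)-h_1$ for $r\in\cS$.

Each removed divisor raises $\dim T$ by one and $\dim H^1$ by at most one. So the
inequality in (4) holds once $P$ is large. Finally, for general $h_4$ the
irreducible divisor $\{h_1h_2=h_4\}$ is not removed in (M1) or (M2). It dominates
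a smooth conic in the $(s,t)$-plane, so it is not removed in (M3) either. Thus
(M4) raises $\dim T(U)$ by exactly one, and we use it if necessary.
\end{proof}

\begin{prop}
\label{prop:hom}
Let $V/k'$ be smooth, and let $\phi:T(U)\ra H^1(V)$ be admissible. Then there are
$c\in\La^*$ and a ring homomorphism $\rho:B\ra\cO(V)$ such that $\rho(A)\subset
k'$ and
\begin{equation}
\label{eqn:rho}
\phi[u]=c\,[\rho(u)]\quad\text{for all }u\in B^*.
\end{equation}
The pair $(c,\rho)$ is unique up to Frobenius twist.
\end{prop}

\begin{proof}
The functions $s$ and $s+t$ are linked. By Proposition~\ref{prop:five}, we can
choose $c$ so that $s$ is controlled. We now use Lemma~\ref{lemm:arith}
repeatedly.

{\em Linear functions.} Let $\lambda,\mu,\nu\in P\setminus0$. Sums of independent
functions show that $t$, $\lambda s$, $\mu t$ and $\nu s'$ are controlled. A
function and its multiple by $\lambda$ have the same class, so
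$\iota(\lambda s)=\epsilon(\lambda)\iota(s)$ with $\epsilon(\lambda)\in k'^*$.
Moreover,
$$
\iota(\lambda s)+\iota(\lambda t)=\iota(\lambda(s+t))\sim\iota(s+t)
=\iota(s)+\iota(t).
$$
Hence the same factor $\epsilon(\lambda)$ serves for $t$, and similarly for $s'$.
Put $\epsilon(0)=0$. Adding the terms one at a time, we see that every
nonconstant element of $\cL_P$ is controlled, with
\begin{equation}
\label{eqn:lin}
\iota(\lambda s+\mu t+\nu s')=
\epsilon(\lambda)\iota(s)+\epsilon(\mu)\iota(t)+\epsilon(\nu)(1-\iota(s)).
\end{equation}
(If $\mu=0$, first add $t$ and then subtract it.) The identity
$(\lambda s+t)+\mu s=(\lambda+\mu)s+t$ shows that $\epsilon$ is additive. In
characteristic $p$, the identity $\lambda(\mu s+t)=\lambda\mu s+\lambda t$ shows
that it is multiplicative. So $\epsilon$ extends to a homomorphism from the ring
generated by $P$ to $k'$.

{\em Sums.} Since $h_3$ is controlled, so are the functions in (M2) and, by the
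trivial relations, those in $\cN$. Following the partial sums of a relation
$\sum\pm w_j=0$ from $h_3$ back to $h_3$, we get $\sum\pm\iota(w_j)=0$. Therefore
$\iota$ extends to an additive map on the group $\langle\cN\rangle$ generated by
$\cN$. This group contains $\cS$, and $\iota(1)=\iota(s)+\iota(s')=1$.

{\em Products.} We have $\iota((r+h_1)(r'+h_2))=\iota(r+h_1)\,\iota(r'+h_2)$ for
all $r,r'\in\cS$, including $0$. Since $r=(r+h_1)-h_1$ and $r'=(r'+h_2)-h_2$,
bilinearity gives
$$
rr'\in\langle\cN\rangle,\qquad\iota(rr')=\iota(r)\iota(r').
$$
In the same way, $\iota(gh_2)=\iota(g)\iota(h_2)$ for $g\in\cE$.

By the choice of $\cS$, the restriction of $\iota$ to $\cS$ defines a ring
homomorphism $B_0\ra L^i$. Together with $\epsilon$, it gives
$\rho:B_0[P]\ra L^i$. By \eqref{eqn:lin} and the rules just proved,
$\rho(w)=\iota(w)$ for all $w$ in (M1)--(M3). These values are nonconstant. In
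case (M4), the functions $h_1h_2$ and $h_4$ are linked, so their quotient is
controlled, with value $\rho(h_1h_2)/\rho(h_4)$. Thus $\rho$ extends to $B$, and
it agrees with $\iota$ on all marked functions.

{\em Units and constants.} Equation \eqref{eqn:rho} holds for $w$ and $1-w$
whenever $w$ is marked. Since $gh_2$ and $h_2$ are marked, it also holds for
$g\in\cE$. In particular, $\rho(A)\subset k'$.

More generally, $\rho(\lambda)\in k'$ for every $\lambda\in B\cap k$. Indeed,
$\lambda\in\Frac(A)$. Put $\mathfrak q=\ker\rho$ and $\mathfrak p=\mathfrak q\cap
A$. Faithful flatness of $A_{\mathfrak p}\ra B_{\mathfrak q}$ gives $\lambda\in
A_{\mathfrak p}$. Lemma~\ref{lemm:props}(3) now gives \eqref{eqn:rho} for all
$u\in B^*$.

{\em Regularity and uniqueness.} For marked $w$, the classes of $\rho(w)$ and
$1-\rho(w)$ lie in $H^1(V)$. So these functions have neither zeros nor poles on
$V$. The ring $B$ is generated over $A$ by the functions $w^{\pm1}$ and
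$(1-w)^{-1}$. After a Frobenius twist, we therefore have $\rho(B)\subset\cO(V)$.

By Lemma~\ref{lemm:unique}, the scalar $c$ is unique up to this twist, and it
determines $\rho$ on the marked functions. These values determine $\rho$ on $\cS$
and on $P$, hence on $B$.
\end{proof}

\section{Weights}
\label{sect:weights}

Let $U$ be as in Lemma~\ref{lemm:props}. Put $H=H^1(U)$, $T=T(U)$ and $R=R(U)$.
We show that case (b) of Theorem~\ref{thm:hom} reduces to case (a).
Proposition~\ref{prop:hom}, applied with $V=U$, has the following consequence:
\begin{itemize}
\item[($*$)] every admissible map $T\ra H$ is a scalar multiple of an
automorphism of $T$ defined over $\Q$.
\end{itemize}

\begin{lemm}
\label{lemm:scalar}
Let $T\subset H'\subset H$ be subspaces. Let $G\subset{\rm GL}(H')$ be a
connected algebraic group preserving $R\cap\wedge^2H'$. Then $G$ acts on $T$ by
scalars.
\end{lemm}

\begin{proof}
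The $g\in G$ with $g(T)\cap W(U)=0$ form a dense open subset. For such $g$, the
map $g|_T$ is admissible by Lemma~\ref{lemm:dep}. By ($*$), $G$ preserves $T$,
and this open subset has countable image in ${\rm PGL}(T)$. Since $\La$ is
uncountable and $G$ is connected, the image is trivial.
\end{proof}

\begin{prop}
\label{prop:weights}
Let $V/k'$ be smooth. Let $\phi:H\ra H^1(V)$ be an isomorphism carrying $R$ onto
$R(V)$. Then $\phi(T)\cap W(V)=0$, so that $\phi|_T$ is admissible.
\end{prop}

\begin{proof}
By generic base change, a general specialization of $V$ has the same triple
$(H^1,R,W)$. So we may assume that $V$ is defined over a finite field $\F_q$.
Identify $H^1(V)$ with $H$ by means of $\phi$, and fix an isomorphism
$\La\simeq\C$.

The Frobenius $F_V$ is a semisimple automorphism of $H$ which preserves $R$ and
has a rational characteristic polynomial. Its eigenvalues have absolute value
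$q^{1/2}$ on $W(V)$ and $q$ on the quotient. A specialization of $U$ gives, in
the same way, an automorphism $F_U$. It acts on $T$ by a scalar which is not one
of its eigenvalues on $W(U)$. After passing to powers, we may assume that each of
$F_U$, $F_V$ generates a Zariski dense subgroup of a torus.

Both tori lie in the identity component $G$ of the stabilizer of $R$. The maximal
tori of $G$ are conjugate, and $G$ preserves $T$ by Lemma~\ref{lemm:scalar}. So,
after composing $\phi$ with an element of $G$, we may assume that $F_U$ and $F_V$
commute.

By Lemma~\ref{lemm:scalar}, $F_V$ acts on $T$ by a scalar $a$. Its multiplicity
exceeds $\frac12\dim H$, so $a\in\Q$. If $|a|=q$, we are done.

Suppose that $a=\pm q^{1/2}$, and let $H'\supset T$ be the $a$-eigenspace. It is
the $H^1$ of an abelian quotient of $\Alb(V)$ on which Frobenius is
multiplication by $a$. Hence $H'=H^1(E^g)$, for a supersingular elliptic curve
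$E$ and a morphism $V\ra E^g$ \cite{Tate}.

The algebra ${\rm End}(E)\otimes\mathbb R$ is Hamilton's quaternion algebra. So
$H^1(E)\simeq\C^2$ has an antilinear automorphism $J$ which commutes with
${\rm End}(E)$ and satisfies $J^2=-1$. Multiplying $J$ by a scalar of modulus
one, we may assume that it fixes the class of a point in $\wedge^2H^1(E)$. Let
$J$ act diagonally on $H'$. It fixes the pullbacks of the point class under all
homomorphisms $E^g\ra E$, and these divisor classes span $\wedge^2H'$.

We claim that $J$ preserves $R'=R\cap\wedge^2H'$. Choose an alteration $V'\ra V$
with a simple normal crossing compactification $\ovl{V'}$. The map $H^2(V)\ra
H^2(V')$ is injective, and the map $V'\ra E^g$ extends to $\ovl{V'}$. A linear
combination of our divisor classes therefore lies in $R'$ iff its pullback to
$\ovl{V'}$ lies in the span of the boundary components in
${\rm NS}(\ovl{V'})\otimes\La$. This condition is defined over $\Q$, which proves
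the claim.

The torus generated by $F_U$ preserves $H'$ and $R'$. Its conjugate by $J$ does
so too, and hence acts on $T$ by scalars, by Lemma~\ref{lemm:scalar}. Thus $F_U$
acts on $J(T)$ by a scalar. We have $J(T)\cap T\neq0$ for dimension reasons, so
this is the same scalar as on $T$. It follows that $J(T)\cap W(U)=0$.

Let $\kappa$ be the complex conjugation of $T$ which fixes the Kummer classes.
Then $J\kappa:T\ra H$ is linear and admissible, so $J(T)=T$ by ($*$). A complex
vector space with an antilinear automorphism of square $-1$ has even dimension.
This contradicts Lemma~\ref{lemm:props}(4).
\end{proof}

\section{Homotopy types}
\label{sect:homotopy}

Let $\T$ be a torus over $k$. Each continuous character
$\chi:\pi_1(\T)^{(\ell)}\ra\La^*$ defines a local system $L_\chi$ of rank one.
These characters form an irreducible space. We use two results of Gabber and
Loeser \cite[Corollaire 2.3.2 and Th\'eor\`eme 5.1.1]{GL} about a perverse sheaf
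$K$ on $\T$, with Euler characteristic $e(K)$.
\begin{itemize}
\item For $\chi$ in a dense open set, the cohomology of $K\otimes L_\chi$ is
concentrated in degree $0$. It has dimension $e(K)$, so that $e(K)\ge0$.
\item If $K$ is simple and $e(K)=0$, then the support of $K$ is invariant under a
one-dimensional subtorus.
\end{itemize}

\begin{prop}
\label{prop:homotopy}
Let $U\subset Y^m$ be a smooth closed subvariety of dimension $n$. Let $f:V\ra U$
be a $k$-morphism from a smooth variety of dimension $n$. Suppose that $f$
realizes an isomorphism of pro-$\ell$ \'etale homotopy types. Then $f$ is finite,
surjective and radicial.
\end{prop}

\begin{proof}
The closed embedding $Y\ra\G_m^2$, $z\mapsto(z,1-z)$, makes $U$ a closed
subvariety of a torus $\T$. Every morphism $\G_m\ra U$ is constant. Hence
$e(K)>0$ for every nonzero perverse sheaf $K$ supported on $U$.

The scalar $c$ lies in $\Q_\ell$. Write $c=a/b$ with $a,b\in\Z_\ell$. The
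isomorphism of homotopy types identifies $L_{\chi^b}|_U$ with $f^*L_{\chi^a}$. It
also identifies their cohomology \cite{AM}, because they are limits of finite
$\ell$-primary local systems with pro-$\ell$ monodromy. The maps
$\chi\mapsto\chi^a$ and $\chi\mapsto\chi^b$ are finite and surjective. So for
general $\chi$ and all $i$,
$$
\dim H^i(V,f^*L_\chi)=\dim H^i(U,L_\chi).
$$

Let $K^j$ be the $j$-th perverse cohomology sheaf of $Rf_*\La[n]$. For general
$\chi$ the perverse Leray spectral sequence degenerates, and the left side above
equals $e(K^{i-n})$. Thus $K^j=0$ for $j\neq0$, and $e(K^0)=e(\La_U[n])$. The
nonzero map from the simple perverse sheaf $\La_U[n]$ to $K^0$ is injective. Its
cokernel has Euler characteristic zero, so it vanishes. We have shown that
\begin{equation}
\label{eqn:acyclic}
Rf_*\La_V=\La_U .
\end{equation}

In particular, $f$ is dominant and has separable degree one. Let $U'$ be the
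normalization of $U$ in $k(V)$. The map $U'\ra U$ is finite, surjective and
radicial. Hence $U'$ is $\Q$-factorial, and it has the same \'etale topology as
$U$. It remains to show that the birational morphism $f':V\ra U'$ is an
isomorphism. Let $Z$ be the complement of the largest open set over which it is
one.

Suppose that $Z$ contains a divisor. The fiber of $f'$ over the generic point of
this divisor is empty, since the local ring there is a discrete valuation ring.
Near a general point of the divisor, $f'$ is then the inclusion of its
complement. So $R^1f_*\La\neq0$, contrary to \eqref{eqn:acyclic}.

Thus $Z$ has codimension $\ge2$, and $H^i(U')=H^i(U'\setminus Z)$ for $i\le2$. By
\eqref{eqn:acyclic}, the restriction $H^i(V)\ra H^i(V\setminus f'^{-1}(Z))$ is
also bijective for $i\le2$. The Gysin sequence shows that $f'^{-1}(Z)$ contains
no divisor. The exceptional locus of a birational morphism to a normal
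$\Q$-factorial variety has pure codimension one. So it is empty, and $f'$ is an
open immersion. If its complement had a component of codimension $j$, purity
would give $R^{2j-1}f_*\La\neq0$. Hence $f'$ is an isomorphism.
\end{proof}

\section{Belyi maps}
\label{sect:belyi}

In this section $k=\ovl{\Q}\subset\C$, and $\pi_1$ is the topological fundamental
group. We build a Belyi map into $U$, in order to show that the constants are
fixed up to complex conjugation.

\begin{cons}
\label{cons:belyi}
Let $U_1$ be a smooth affine variety of dimension $\ge2$, and let
$x_0\in U_1(k)$. Choose a number field $\Q(\theta)$ of degree $\ge3$ over which
$U_1$, $x_0$ and a set of units spanning $T(U_1)$ are defined. By
Lemma~\ref{lemm:net}, there is a regular function $v$ over $\Q(\theta)$ with
irreducible fibers. Adding a constant, we may assume that
$v(x_0)\notin\{0,1,\theta\}$.

Mochizuki's form of Belyi's theorem \cite{Mo} states that, for disjoint finite
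sets of algebraic points on a curve, some Belyi map sends the first set into
$\{0,1,\infty\}$ and the second into $Y$. So there are a finite set
$\Sigma\subset k$ and a finite \'etale map
$$
\beta:\A^1\setminus\Sigma\ra Y,\qquad 0,1,\theta\in\Sigma,\quad
v(x_0)\notin\Sigma .
$$
The rational function $\beta$ is defined over $F=\Q(\Sigma)$.

Put $U_2=U_1\setminus v^{-1}(\Sigma)$. Apply Lemma~\ref{lemm:net} to $U_2$, with
$M=\langle1,\beta(v)\rangle$ and with $v$ in the role of $u_0$. We obtain a
regular function $u$ over $F$ such that all the loci $\{u=\lambda\}$ and
$\{u=\beta(v)\}$ are irreducible divisors on which $v$ is nonconstant. In
particular, $u$ and $v$ are algebraically independent, and $\{u=\beta(v)\}$ is
not a fiber of $u$. Adding a constant to $u$, we may assume that $x_0$ lies in
$$
U_0=U_2\setminus\{u(1-u)(u-\beta(v))=0\}.
$$
The space $T(U_0)$ is spanned by units defined over $F$.

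Now perform Construction~\ref{cons} over $F$, with $u_0=u$. This is possible
because $[F:\Q]\ge3$. We take $\Sigma\subset A\subset F$, and we arrange that
$B^*$ contains $u$, $1-u$, $u-\beta(v)$ and all $v-a$ with $a\in\Sigma$. By
Lemma~\ref{lemm:props}(1), the map $u:U\ra Y$ is surjective, with irreducible
fibers.
\end{cons}

\begin{lemm}
\label{lemm:free}
Let $V\ra C$ be a pencil over $\C$. Let $N\subset\pi_1(V)$ be the image of the
fundamental group of a general fiber. Suppose that a surjection from $\pi_1(V)$
onto a free group maps $N$ into a subgroup of infinite index. Then it factors
through $\pi_1(C)$.
\end{lemm}

\begin{proof}
The group $N$ is finitely generated and normal. The kernel of the surjection
$\pi_1(V)/N\ra\pi_1(C)$ is normally generated by torsion elements, namely the
loops around special fibers. A finitely generated normal subgroup of infinite
index in a free group is trivial, and free groups have no torsion.
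\end{proof}

\begin{prop}
\label{prop:conj}
Let $V/\C$ be smooth, and let $\Phi:\pi_1(V)\ra\pi_1(U_\C)$ be an isomorphism.
Let $(c,\rho)$ be the pair given by Propositions~\ref{prop:weights} and
\ref{prop:hom}. After replacing $V$ by its complex conjugate if necessary, $c=1$
and $\rho$ is the identity on $A$.
\end{prop}

\begin{proof}
Let $\sigma:F\ra\C$ be the embedding induced by $\rho$. Put $u'=\rho(u)$ and
$v'=\rho(v)$. By admissibility these functions are algebraically independent.

Factor $u':V\ra Y$ through a pencil $V\ra C$. The surjection
$u_*\Phi:\pi_1(V)\ra\pi_1(Y)$ sends the group of a general fiber into the
commutator subgroup, by \eqref{eqn:rho} for $u$ and $1-u$. By
Lemma~\ref{lemm:free}, it factors through a surjection
$\psi:\pi_1(C)\ra\pi_1(Y)$. Now apply the same lemma to the pencil $u:U\ra Y$ and
the surjection $\pi_1(U_\C)\simeq\pi_1(V)\ra\pi_1(C)$. It gives an inverse of
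$\psi$.

The curve $C$ dominates $Y$ and has the same Euler characteristic, so $C=Y$. The
automorphism $\psi$ acts on $H^1(Y)$ as the scalar $c$. Hence $c=\pm1$.
Conjugating $V$ changes the sign, so we may assume that $c=1$. By Nielsen's
theorem ${\rm Out}(\pi_1(Y))={\rm GL}_2(\Z)$, so $\psi$ is inner. After
conjugating $\Phi$, we have $u_*\Phi=u'_*$.

It follows that $\Phi$ identifies the fundamental groups of the coverings
$$
\tilde U=\{\beta(z)=u\}\ra U_\C,\qquad\tilde V=\{\beta(z')=u'\}\ra V,
$$
compatibly with their maps to $\pi_1(\A^1\setminus\Sigma)$. The induced map
$\tilde\phi:H^1(\tilde U)\ra H^1(\tilde V)$ preserves the vanishing of cup
products and commutes with transfer. For $a\in\Sigma$ it satisfies
$$
\tilde\phi[z-a]=[z'-a],\qquad\tilde\phi[v-a]=[v'-\sigma(a)].
$$

The function $z-v$ is a unit on $\tilde U$, since $z=v$ would imply $u=\beta(v)$.
Its norm is $u-\beta(v)$ times a constant and a monomial in $u$, $1-u$ and the
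$v-a$. Put $\zeta=\tilde\phi[z-v]$. Choose a divisorial valuation of $\C(V)$
lying over the curve $u'=\beta^\sigma(v')$ in the $(u',v')$-plane. The transfer
of $\zeta$ has nonzero residue at this valuation. Therefore
$\partial_D\zeta\neq0$ for some prolongation $D$ to $\C(\tilde V)$. The functions
$z'$ and $v'$ are nonconstant on $D$.

For $a\in\Sigma$, the function $(z-a)/(v-a)$ is an exceptional unit on
$\tilde U$. Its Steinberg relation gives
$$
\Big[\frac{z'-a}{v'-\sigma(a)}\Big]\cup\big(\zeta-[v'-\sigma(a)]\big)=0 .
$$
Taking the residue along $D$, we find that $z'-a=\lambda_a(v'-\sigma(a))$ on $D$,
with $\lambda_a\in\C^*$. Since $v'$ is nonconstant on $D$, neither
$\lambda=\lambda_a$ nor $a-\lambda\sigma(a)$ depends on $a$. Taking $a=0$ and
$a=1$ gives $\lambda=1$ and $\sigma(a)=a$ for all $a\in\Sigma$. Finally, $\Sigma$
generates $F$.
\end{proof}

\section{Proof}
\label{sect:proof}

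We now assemble the results stated in the introduction.

\medskip

{\em Step 1.} Let $x_0\in X$ be a closed point, and let $U_0$ be any affine
neighborhood of it. Construction~\ref{cons} and Lemma~\ref{lemm:props} give an
affine $U$ with $x_0\in U\subset U_0$, together with the rings $A$ and $B$. These
sets $U$ form a basis of neighborhoods. Over $\ovl{\Q}$ we use
Construction~\ref{cons:belyi}, which is a special case.

\medskip

{\em Step 2.} Case (a) of Theorem~\ref{thm:hom} is Proposition~\ref{prop:hom}.
Case (b) reduces to it by Proposition~\ref{prop:weights}.

\medskip

{\em Step 3.} Let $k=k'$ be $\ovl{\Q}$ or $\ovl{\F}_p$. An isomorphism
$\pi^c(V)\simeq\pi^c(U)$ puts us in case (b). The resulting map $A\ra k$ is
injective, so it extends to an automorphism $\sigma$ of $k$. Then $\rho$ extends
to a $\sigma$-linear map on $k[U]=B\otimes_Ak$. Every unit of $U$ has a power in
$k^*B^*$, so the corresponding morphism $f$ realizes the given isomorphism. This
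proves Theorem~\ref{thm:etale}(1).

\medskip

{\em Step 4.} The conjugate $U^\sigma$ is isomorphic to $U$ as a scheme, and it
is closed in a power of $Y$ by Lemma~\ref{lemm:props}(2). Apply
Proposition~\ref{prop:homotopy} to the $k$-morphism $V\ra U^\sigma$. This proves
Theorem~\ref{thm:etale}(2), since in characteristic zero a finite, surjective,
radicial morphism of smooth varieties is an isomorphism.

\medskip

{\em Step 5.} Theorem~\ref{thm:top}(1) is Proposition~\ref{prop:conj}. A homotopy
equivalence $V(\C)\ra U(\C)$ induces an isomorphism of pro-$\ell$ \'etale
homotopy types \cite{AM}. So Theorem~\ref{thm:top}(2) follows from
Proposition~\ref{prop:homotopy}.

\medskip

{\em Step 6.} One direction of Corollary~\ref{coro:belyi} follows from
Theorem~\ref{thm:top}(2), since homeomorphic varieties have the same dimension.
Conversely, let $U$ have the stated property. Spread it out, together with a
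normal crossing compactification, over a smooth variety defined over $\ovl{\Q}$.
After shrinking the base, the family is topologically locally trivial. So $U$ is
homeomorphic to a fiber over a $\ovl{\Q}$-point. This fiber, or its complex
conjugate, is then isomorphic to $U$, and both are defined over $\ovl{\Q}$. \qed

\end{document}
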